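\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Co}{\mathbb{C}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
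\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\T}{\mathsf{T}}

\title[Bounded Cartan orbits with inhomogeneous closures]{Bounded Cartan orbits with inhomogeneous closures \\ in all simple Lie groups of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{37A17; 22E40, 37C85, 20G30}
\keywords{homogeneous spaces, diagonal actions, orbit closures, bounded orbits}

\begin{document}

\begin{abstract}
Let $X=G/\Gamma$, where $G$ is a simple Lie group of real rank at least two and $\Gamma$ is a lattice, and let $A$ be a maximal connected $\R$-diagonalizable subgroup of $G$. Margulis conjectured that an $A$-orbit in $X$ has homogeneous closure unless it has a one-parameter factor. We show that every such $G$, including $\SL_3(\R)$, has both a compact and a non-compact quotient in which this fails for a dense set of points with bounded orbits. If the Dynkin diagram of $G$ has no symmetries, it fails for every lattice. The closures are computed exactly: they are finite unions of orbits indexed by the faces of the Weyl fan. For every lattice in $\Sp_{2m}(\R)$, $m\ge2$, we also find a set of Hausdorff dimension at least $m+2$ of points whose orbit closures are compact, nowhere dense, and not covered by countably many orbits of proper closed subgroups.
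\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected Lie group, let $\Gamma\subset G$ be a lattice, and put $X=G/\Gamma$. A closed subset of $X$ is called {\sl homogeneous} if it is a single orbit of a closed subgroup of $G$. Given a subgroup of $G$, one would like to know whether the closures of its orbits are homogeneous. For subgroups generated by one-parameter unipotent subgroups they always are, by Ratner's theorem \cite{R}. One-parameter diagonalizable subgroups behave in the opposite way and have many bounded orbits with fractal closures; see e.g.\ \cite{KM, EKR}. Diagonalizable subgroups of dimension at least two have long been expected to be rigid, and \cite{LW, EKL} give strong evidence for this in the space of unimodular lattices.

From now on $G$ is a connected simple Lie group with finite center and of real rank $r\ge2$, and $A\subset G$ is a maximal connected subgroup which is $\Ad$-diagonalizable over $\R$. Thus $\dim A=r$, and $A$ is unique up to conjugation. We refer to its orbits as {\sl Cartan orbits}. An example of Rees, see \cite[\S5]{LW}, shows that the behavior of one-parameter flows can reappear inside a closed orbit of a smaller group. This leads to the following notions.

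\begin{defn}[One-parameter factors and exotic points]\label{def:exotic}
The orbit $Ax$ has a {\sl one-parameter factor} if there are a closed subgroup $H\supset A$ with $Hx$ closed, and a continuous homomorphism $\varphi$ from $H$ to a Lie group, such that $\dim\varphi(A)=1$. A point $x\in X$ is {\sl exotic} if $\overline{Ax}$ is compact and not homogeneous, and $Ax$ has no one-parameter factor.
\end{defn}

Margulis \cite[\S1.1]{M2} conjectured that an orbit of a diagonalizable group either has homogeneous closure or has a one-parameter factor. (He imposes further conditions on $\varphi$, which we will not need.) In particular, the conjecture says that there are no exotic points.

The first counterexamples were found by Maucourant \cite{Mau}, for certain proper subgroups of the diagonal group in $\SL_n(\R)$, $n\ge6$. For the full group $A$ they were given by Shapira \cite{S}, see also \cite{LS}, and by Tomanov \cite{T2}. All these Cartan orbits are unbounded. Corrected conjectures were then proposed by Tomanov \cite[Conjecture 2]{T1} and Lindenstrauss \cite[Conjecture 7]{L}. Both predict that for a non-dense orbit the set $\overline{Ax}\smallsetminus Ax$ is covered by finitely many orbits of proper closed subgroups of a special kind.

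Very recently Wang and Wei found the first exotic points. Following them, say that $Ax$ is {\sl countably strongly inhomogeneous} if $\overline{Ax}\smallsetminus Ax$ cannot be covered by countably many orbits of proper closed subgroups of $G$.

\begin{thm}[{\cite[Theorem A]{WW}}]\label{thm:WW}
For $m\ge2$ the space $\Sp_{2m}(\R)/\Sp_{2m}(\Z)$ contains a bounded, countably strongly inhomogeneous Cartan orbit.
\end{thm}

This leaves open whether Margulis' conjecture holds for bounded Cartan orbits in the other simple groups, and whether it holds for Cartan orbits on compact quotients. As far as we know, no counterexample was available in either case. Our first result answers both questions for all $G$.

\begin{thm}\label{thm:main}
Let $G$ be a connected simple Lie group with finite center and of real rank at least two, and let $\fg=\Lie(G)$.
\begin{itemize}
\item[\rm(a)] There exist a cocompact lattice and a non-uniform lattice in $G$ for each of which the exotic points are dense in $X$.
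\item[\rm(b)] If $\fg\otimes\Co$ is simple of type $B_n$, $C_n$, $E_7$, $E_8$, $F_4$ or $G_2$, then the exotic points are dense in $X$ for every lattice in $G$.
\end{itemize}
In both cases the dense set can be chosen to consist of points $x$ for which $\overline{Ax}$ is a finite union of $A$-orbits. If $G$ is split, then in addition $G$ is the only closed subgroup $H\supset A$ for which $Hx$ is closed.
\end{thm}

The closures are described in Theorem \ref{thm:quadratic} below. For $\SL_n(\R)$ the examples are completely explicit.

\begin{cor}\label{cor:SLn}
Let $n\ge3$, let $\vartheta$ be $2^{1/2}$ or $2^{1/4}$, let $\sigma$ be the automorphism $\vartheta\mapsto-\vartheta$ of $K=\Q(\vartheta)$, and put
\[
\Gamma=\{\gamma\in\SL_n(\cO_K):\sigma(\gamma)^\T\gamma=I\}.
\]
This is a lattice in $\SL_n(\R)$, cocompact when $\vartheta=2^{1/4}$. Let $g\in\SL_n(\Q)$ be such that no permutation of the coordinates makes $gg^\T$ block diagonal with at least two blocks. Then $g\Gamma$ is exotic for the positive diagonal group $A$.
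\end{cor}

Here the limit orbits come from applying the Gram--Schmidt process to the rows of $g$, grouped and ordered in all possible ways.

Our second result shows that in the symplectic group the corrected conjectures also fail for every lattice, and in particular on compact quotients. Here and below $\dim$ denotes Hausdorff dimension.

\begin{thm}\label{thm:Sp}
Let $m\ge2$ and let $\Gamma$ be any lattice in $G=\Sp_{2m}(\R)$. Let $\mathcal W$ be the set of $x\in X$ such that $Ax$ is bounded, nowhere dense and countably strongly inhomogeneous. Then $\dim(\mathcal W\cap O)\ge m+2$ for every non-empty open $O\subset X$.
\end{thm}

We do not settle the conjecture of Cassels--Swinnerton-Dyer and Margulis that bounded Cartan orbits in $\SL_n(\R)/\SL_n(\Z)$, $n\geq 3$, are compact. The closures in Theorem \ref{thm:main} contain compact orbits, and in that space such closures are homogeneous by \cite{LW}.

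The proof of Theorem \ref{thm:main} is closest to the work of Tomanov \cite{T2,T3}. For products of groups over two places, he showed that closures of locally divergent orbits are finite unions of orbits indexed by parabolic subgroups. We work at a single place, and the role of the second place is played by Galois conjugation in a quadratic extension. The limit orbits then come from anisotropic tori, which is why the orbits stay bounded. The points used in Theorem \ref{thm:Sp} are modelled on those of \cite{WW}. We replace the use of Mahler's criterion in that paper by an argument which locates the closure, and which therefore remains meaningful on compact quotients.

\section{Reduction to quadratic points}\label{sec:reduction}

Algebraic groups are denoted by boldface letters. We first describe the arithmetic situation in which we work.

\begin{defn}[Quadratic data]\label{def:data}
A set of {\sl quadratic data} consists of the following.
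\begin{itemize}
\item A totally real number field $F\subset\R$ and a quadratic extension $K\subset\R$ of $F$, such that every embedding of $K$ in $\Co$ which is not the identity on $F$ is non-real. The non-trivial automorphism of $K/F$ is denoted by $\sigma$.
\item A connected semisimple $F$-group $\bG$ which is compact at all archimedean places of $F$ other than the given one, and such that $G=\bG(\R)^\circ$ has simple Lie algebra $\fg$.
\item An $F$-torus $\bS\subset\bG$, of dimension equal to the real rank of $G$, which splits over $K$ and on whose characters $\sigma$ acts by $-1$.
\item A subgroup $\Gamma\subset G$ commensurable with $\bG(\cO_F)$.
\end{itemize}
Then $\Gamma$ is a lattice in $G$, cocompact if $F\ne\Q$ \cite[Ch.\ 4]{PR}. Since $K\subset\R$, the torus $\bS$ is a maximal $\R$-split torus, and we take $A=\bS(\R)^\circ$ and $\fa=\Lie(A)$.
\end{defn}

\begin{defn}[Faces and their subgroups]\label{def:faces}
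Let $\fg_\alpha$ be the root spaces of $\fa$ in $\fg$. The kernels of the roots cut $\fa$ into finitely many relatively open cones, the faces of the Weyl fan. We denote the set of all faces, including $\{0\}$, by $\cF$. For $\tau\in\cF$ let
\begin{itemize}
\item $\bS_\tau\subset\bS$ be the subtorus whose real Lie algebra is the span of $\tau$, and $A_\tau=\bS_\tau(\R)^\circ$;
\item $\bL_\tau$ be the centralizer of $\bS_\tau$ in $\bG$;
\item $\bU_\tau$ be the unipotent subgroup whose real Lie algebra is the sum of those $\fg_\alpha$ for which $\alpha$ is negative on $\tau$.
\end{itemize}
These groups are defined over $K$. Since $\sigma$ acts by $-1$ on the characters of $\bS$, it preserves $\bS_\tau$ and $\bL_\tau$ and interchanges $\bU_\tau$ with $\bU_{-\tau}$. Multiplication is a $K$-isomorphism of $\bU_\tau\times\bL_\tau\times\bU_{-\tau}$ onto a Zariski open subset $\Omega_\tau$ of $\bG$, see \cite[14.21]{B2}.
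\end{defn}

\begin{defn}[Regular elements]\label{def:regular}
For $g\in\bG(K)\cap G$ put $c(g)=g\,\sigma(g)^{-1}$. Call $g$ {\sl regular} if $c(g)\in\Omega_\tau$ for all $\tau\in\cF$. In that case we write
\begin{equation}\label{eq:factor}
c(g)=u_\tau l_\tau v_\tau,\qquad u_\tau\in\bU_\tau(K),\ l_\tau\in\bL_\tau(K),\ v_\tau\in\bU_{-\tau}(K),
\end{equation}
and set $g_\tau=u_\tau^{-1}g\in G$. Note that $g_{\{0\}}=g$.
\end{defn}

Theorem \ref{thm:main} and its corollary will be deduced from the next two statements.

\begin{thm}\label{thm:quadratic}
Fix quadratic data. Let $g$ be regular and $x=g\Gamma$.
\begin{itemize}
\item[\rm(i)] The set $\overline{Ax}$ is compact and equals $\bigcup_{\tau\in\cF}Ag_\tau\Gamma$.
\item[\rm(ii)] Let $H\supset A$ be a closed subgroup with $Hx$ closed. Then $\fh=\Lie(H)$ contains all the root space components of $\log u_\tau$, for every $\tau\in\cF$.
\item[\rm(iii)] There is a dense subset of $G$ consisting of regular $g$ with the following property. For every $H$ as in {\rm(ii)}, the algebra $\fh$ meets each $\fg_\alpha$ non-trivially, and every ideal of $\fh$ which meets $\fa$ non-trivially contains $\fa$.
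\end{itemize}
\end{thm}

\begin{prop}\label{prop:existence}
Let $\fg$ be a real simple Lie algebra of real rank at least two.
\begin{itemize}
\item[\rm(a)] There are quadratic data with $G=\Aut(\fg)^\circ$ and $\Gamma$ cocompact, and there are quadratic data with $G=\Aut(\fg)^\circ$ and $\Gamma$ non-uniform.
\item[\rm(b)] If $\fg$ is as in Theorem {\rm\ref{thm:main}(b)}, then every lattice in $\Aut(\fg)^\circ$ is part of a set of quadratic data.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main} from Theorem \ref{thm:quadratic} and Proposition \ref{prop:existence}]
In case (a) let $\Gamma$ be the preimage in $G$ of one of the lattices from Proposition \ref{prop:existence}(a). In both cases $\Ad(G)$ and $\Ad(\Gamma)$ then belong to a set of quadratic data, and after conjugating $A$ we may assume that $\Ad(A)=\bS(\R)^\circ$. Let $\pi:X\to\Ad(G)/\Ad(\Gamma)$ be the natural finite covering. Take $x\in X$ such that $\pi(x)$ is represented by an element as in Theorem \ref{thm:quadratic}(iii). Such points are dense in $X$.

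By Theorem \ref{thm:quadratic}(i), $\overline{Ax}$ is compact and is a finite union of $A$-orbits. In particular $\dim\overline{Ax}=r$. Let $H\supset A$ be a closed subgroup with $Hx$ closed. Finite coverings are closed maps, so $\Ad(H)$ is closed and has a closed orbit through $\pi(x)$. Hence the conclusion of Theorem \ref{thm:quadratic}(iii) holds for $\fh$.

Suppose that $\overline{Ax}$ is homogeneous. Its setwise stabilizer $H$ is then closed, contains $A$, and satisfies $Hx=\overline{Ax}$. Since $\fh$ meets the root spaces, $\dim Hx>r$, a contradiction.

Suppose next that $(H,\varphi)$ is a one-parameter factor. The kernel of $d\varphi$ is an ideal of $\fh$ which meets $\fa$ in a hyperplane. This hyperplane is non-zero because $r\ge2$. So the kernel contains $\fa$, again a contradiction. Thus $x$ is exotic.

Finally, if $G$ is split then the root spaces are one-dimensional. In that case $\fh$ contains all of them, and $H=G$.
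\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:SLn} from Theorem \ref{thm:quadratic}]
Let $F=\Q(\vartheta^2)$, let $\bG$ be the special unitary group of the form $\sum z_i\sigma(z_i)$ over $K/F$, and let $\bS$ be its diagonal torus. These are quadratic data with $G=\SL_n(\R)$. We have $\bG(K)=\SL_n(K)$, with Galois action $g\mapsto(\sigma(g)^\T)^{-1}$. For $g\in\SL_n(\Q)$ the matrix $c=c(g)=gg^\T$ is positive definite. So it has a block Cholesky factorization for every ordered partition of the coordinates, that is, $g$ is regular. By Theorem \ref{thm:quadratic}(i), the closure of $Ag\Gamma$ is compact and different from $X$.

Fix $j$, and let $\tau$ be the face for which $\Lie(\bU_\tau)$ is spanned by the elementary matrices $E_{ij}$, $i\ne j$. Comparing the $j$-th columns in \eqref{eq:factor} gives
\[
\log u_\tau=\sum_{i\ne j}\frac{c_{ij}}{c_{jj}}E_{ij}.
\]
By Theorem \ref{thm:quadratic}(ii), if $H\supset A$ is closed and $Hg\Gamma$ is closed, then $E_{ij}\in\fh$ whenever $i\neq j$ and $c_{ij}\ne0$. The matrix $c$ is symmetric, and the graph of its non-zero entries is connected. Hence $H=G$. It follows that the closure is not homogeneous and, $G$ being simple, that there is no one-parameter factor.
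\end{proof}

\section{Quadratic data in arithmetic groups}\label{sec:data}

In this section we prove Proposition \ref{prop:existence}. We use the {\sl real approximation theorem} \cite[Theorem 7.7]{PR}: the rational points of a connected linear algebraic group over a number field are dense in the product of its groups of points over the archimedean completions. For $\bG$ and $K/F$ as in Definition \ref{def:data} it shows that
\begin{equation}\label{eq:approx}
\{(g,\sigma(g)):g\in\bG(K)\}\ \text{ is dense in }\ \bG(\R)\times\bG(\R).
\end{equation}

Part (a) follows Borel's construction of cocompact lattices \cite{B1}. We need his rational form to be compatible with a maximal split torus, so we include the argument.

\begin{lem}\label{lem:Qform}
Let $\fg=\fk\oplus\fp$ be a Cartan decomposition of a real semisimple Lie algebra, with involution $\theta$, and let $\fa\subset\fp$ be a maximal abelian subspace. Then $\fg$ has a $\theta$-stable $\Q$-form $\fg_\Q=\fk_\Q\oplus\fp_\Q$ such that $\fa$ is spanned by elements of $\fg_\Q$ with rational $\operatorname{ad}$-eigenvalues.
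\end{lem}

\begin{proof}
Let $\fu=\fk\oplus i\fp$ be the compact form, and let $\fc\supset i\fa$ be a maximal abelian subalgebra of $\fu$. It is $\theta$-stable, and its $(-1)$-eigenspace is $i\fa$. Let $T$ be the corresponding maximal torus of $\Aut(\fu)^\circ$. Choose a Chevalley system $\{h_\beta,e_\beta\}$ of $\fg\otimes\Co$ relative to $\fc\otimes\Co$ such that $\fu$ is the real span of the vectors
\[
ih_\beta,\qquad e_\beta-e_{-\beta},\qquad i(e_\beta+e_{-\beta}).
\]
Their rational span $\fu_\Q$ is the intersection of $\fu$ with the $\Q(i)$-span of the system.

Let $\theta_0$ be the automorphism sending $e_{\pm\beta}$ to $e_{\pm\theta\beta}$ for all simple roots $\beta$. It preserves $\fu$, agrees with $\theta$ on $\fc$, and permutes the vectors $\pm e_\beta$. Hence $\theta=t\theta_0$ with $t\in T$. Write $t=t_1s^2$, where $t_1,s\in T$, $\theta(t_1)=t_1$ and $\theta(s)=s^{-1}$. Then $s^{-1}\theta s=t_1\theta_0$. After replacing the Chevalley system by its image under $s$, we may therefore assume that $t$ commutes with $\theta_0$.

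Now $1=\theta^2=t^2\theta_0^2$ and $\theta_0^2e_\beta=\pm e_\beta$, so the eigenvalues of $t$ are fourth roots of unity. Thus $\theta$ preserves the $\Q(i)$-span of the system, and hence $\fu_\Q$. Let $\fk_\Q$ be its $(+1)$-eigenspace in $\fu_\Q$, and let $\fp_\Q$ be $i$ times its $(-1)$-eigenspace. Then $\fg_\Q=\fk_\Q\oplus\fp_\Q$ is a $\Q$-form of $\fg$, and $\fa\cap\fg_\Q$ spans $\fa$ and consists of rational combinations of the $h_\beta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:existence}{\rm(a)}]
Let $K=F(\sqrt a)$ be as in Definition \ref{def:data}, so that $a$ is positive and all its other conjugates are negative. With the notation of Lemma \ref{lem:Qform}, put
\[
\fg_F=(\fk_\Q\otimes F)\oplus\sqrt a\,(\fp_\Q\otimes F)\subset\fg,\qquad\bG=\Aut(\fg_F)^\circ.
\]
The Lie algebra $\fg_F$ becomes $\fg$ at the given place of $F$, and becomes the compact algebra $\fk\oplus i\fp$ at the other archimedean places. Over $K$ it equals $\fg_\Q\otimes K$, with Galois action $\theta\otimes\sigma$. The split torus $\bS$ of $\Aut(\fg_\Q)$ with Lie algebra $\fa$ is inverted by $\theta$. So $\bS$ is an $F$-torus of $\bG$ which splits over $K$, and $\sigma$ acts on its characters by $-1$. We obtain quadratic data. For $F=\Q(\sqrt2)$ and $a=\sqrt2$ the lattice is cocompact.

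For a non-uniform lattice take $F=\Q$. Choose a root $\alpha$ and a non-zero $E\in\fg_\alpha\cap\fg_\Q$, and put $E'=-\theta E$. Then $[E,E']=Nh$, where $N$ is a positive rational number, $h\in\fa\cap\fg_\Q$ and $\alpha(h)=2$. Choose $y\in\Q$ such that $a=N(y^2+N)$ is not a square in $\Q$. The non-zero element
\[
\xi=(y^2+N)(E-E')+\sqrt a\,(yh+E+E')
\]
belongs to $\fg_F$. In the two-dimensional representation of $\langle E,h,E'\rangle\cong\mathfrak{sl}_2(\R)$ its determinant is $N(y^2+N)^2-a(y^2+N)=0$. So $\xi$ is nilpotent, and the lattice is non-uniform by Godement's criterion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:existence}{\rm(b)}]
By the arithmeticity theorem \cite[Ch.\ IX]{M1}, the given lattice is commensurable with $\bG(\cO_F)$, where $F\subset\R$ is totally real and $\bG$ is an absolutely simple adjoint $F$-group which is compact at the other archimedean places. We have to find $K$ and $\bS$.

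The Dynkin diagram has no symmetries. Hence $\bG$ is an inner form of the split group, the Galois group preserves the type of each parabolic subgroup, and opposite parabolic subgroups have the same type. Moreover the center $\mathbf Z$ of the simply connected cover has order at most $2$.

The group $\bG$ splits over $F_v$ for all but finitely many finite places $v$ \cite[Theorem 6.7]{PR}. At any finite place $v$ it splits over every quadratic extension of $F_v$. Indeed, such an extension kills the class of $\bG$ in $H^2(F_v,\mathbf Z)$, a group which embeds in the $2$-torsion of the Brauer group; and $H^1$ of a simply connected semisimple group over a $p$-adic field is trivial \cite[Theorem 6.4]{PR}.

By weak approximation choose a non-square $a\in F$ which is positive at the given place, negative at the other real places, and a non-square at every finite place where $\bG$ is not split. Put $K=F(\sqrt a)$. Then $\bG$ splits over every completion of $K$, except possibly the two real ones, where it is $\bG_\R$.

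Let $\mathcal P$ be the $F$-variety of parabolic subgroups which have the same type as a minimal parabolic subgroup of $\bG_\R$. We have just seen that $\mathcal P$ has points over all completions of $K$. Projective homogeneous varieties of connected linear groups over number fields satisfy the Hasse principle, by a theorem of Harder \cite{H}; see also \cite[\S7]{Bv}. So there is a point $\bP\in\mathcal P(K)$. Opposite pairs form a non-empty Zariski open subset of $\mathcal P\times\mathcal P$. By \eqref{eq:approx} we may thus conjugate $\bP$ by an element of $\bG(K)$ so that $\sigma(\bP)$ is opposite to $\bP$.

The Levi subgroup $\bP\cap\sigma(\bP)$ is defined over $F$. Let $\bS$ be its connected center. It splits over $K$, because $\bG$ is an inner form and $\bP$ is defined over $K$. Its dimension is the real rank $r$, because $\bP$ is minimal over $\R$. The maximal parabolic subgroups $\bQ_1,\dots,\bQ_r$ containing $\bP$ correspond to $r$ linearly independent rays in the cocharacter space of $\bS$. Both $\sigma(\bQ_i)$ and the parabolic subgroup given by the opposite ray contain $\sigma(\bP)$ and have the type of $\bQ_i$, so they coincide. Thus $\sigma$ reverses each of the $r$ rays. As it preserves the cocharacter lattice, it acts by $-1$.
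\end{proof}

\section{Proof of Theorem \ref{thm:quadratic}}\label{sec:proof}

Fix quadratic data and a regular element $g$, and write $x=g\Gamma$ and $x_\tau=g_\tau\Gamma$. For $a\in A$ we have
\begin{equation}\label{eq:asymptotic}
ax=(au_\tau a^{-1})\,ax_\tau .
\end{equation}
The first factor tends to the identity as $\log a$ moves deep into $\tau$. The following lemma controls the second factor.

\begin{lem}\label{lem:compact}
For every $\tau\in\cF$ the stabilizer of $x_\tau$ in $A_\tau$ is a lattice in $A_\tau$.
\end{lem}

\begin{proof}
The element $c=c(g)$ satisfies $\sigma(c)=c^{-1}$. By \eqref{eq:factor} this reads
\[
\sigma(u_\tau)\,\sigma(l_\tau)\,\sigma(v_\tau)=v_\tau^{-1}\,l_\tau^{-1}\,u_\tau^{-1}.
\]
Both sides are factorizations in $\bU_{-\tau}\bL_\tau\bU_\tau$, so $\sigma(u_\tau)=v_\tau^{-1}$. Therefore
\[
g_\tau\,\sigma(g_\tau)^{-1}=u_\tau^{-1}c\,\sigma(u_\tau)=l_\tau .
\]
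Consider the $K$-embedding $j:\bS_\tau\to\bG$, $j(s)=g_\tau^{-1}sg_\tau$. Since $l_\tau$ centralizes $\bS_\tau$, its Galois conjugate is
\[
s\mapsto\sigma(g_\tau)^{-1}s\,\sigma(g_\tau)=g_\tau^{-1}l_\tau\,s\,l_\tau^{-1}g_\tau=j(s).
\]
So $j$ is defined over $F$, and it maps a finite index subgroup of $\bS_\tau(\cO_F)$ into $\Gamma$. This subgroup fixes $x_\tau$.

As $\sigma$ acts by $-1$ on its characters, $\bS_\tau$ is a power of the norm one torus of $K/F$. The field $K$ has two real places and $[F:\Q]-1$ complex ones, so its unit rank exceeds that of $F$ by one. Hence $K$ has a unit $\varepsilon>1$ of norm one over $F$. Tuples of powers of $\varepsilon$ form a lattice in $A_\tau$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quadratic}{\rm(i)}]
Fix $\tau\in\cF$. The cone $\tau$ is open in its span, so by Lemma \ref{lem:compact} there is $b_\tau\in\exp\tau$ with $b_\tau x_\tau=x_\tau$. By \eqref{eq:asymptotic},
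\begin{equation}\label{eq:limit}
b_\tau^n x=(b_\tau^nu_\tau b_\tau^{-n})\,x_\tau,\qquad\text{and}\qquad b_\tau^nu_\tau b_\tau^{-n}\to e\ \text{ as }n\to\infty.
\end{equation}
Thus $Ax_\tau\subset\overline{Ax}$.

Conversely, let $(\lambda_n)$ be any sequence in $\fa$. Passing to a subsequence, we may assume that it lies in one closed Weyl chamber, and that $\alpha(\lambda_n)$ converges in $[0,\infty]$ for each simple root $\alpha$ of this chamber. Let $I$ be the set of simple roots for which the limit is finite. Let $\tau$ be the face on which the roots in $I$ vanish and the other simple roots are positive.

Expanding $\lambda_n$ in the basis dual to the simple roots, we write $\exp\lambda_n=a'_na_n$. Here $(a'_n)$ converges in $A$, while $a_n\in A_\tau$ and $\alpha(\log a_n)\to\infty$ for all simple $\alpha\notin I$. Then $a_nu_\tau a_n^{-1}\to e$, and
\[
\exp(\lambda_n)x=a'_n\,(a_nu_\tau a_n^{-1})\,a_nx_\tau .
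\]
The points $a_nx_\tau$ lie in $A_\tau x_\tau$, which is compact by Lemma \ref{lem:compact}. So a subsequence of $\exp(\lambda_n)x$ converges to a point of $Ax_\tau$. This proves both the compactness of $\overline{Ax}$ and the formula for it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quadratic}{\rm(ii)}]
By (i) we have $x_\tau\in Hx$. Since this orbit is closed, the map $H\to Hx$, $h\mapsto hx_\tau$, is open. By \eqref{eq:limit} there are therefore $h_n\in H$ with $h_n\to e$ and
\[
h_nx_\tau=(b_\tau^nu_\tau b_\tau^{-n})\,x_\tau .
\]
The stabilizer of $x_\tau$ in $G$ is discrete, so $h_n=b_\tau^nu_\tau b_\tau^{-n}$ for large $n$. As $H$ is closed and $\Ad(b_\tau^n)\log u_\tau\to0$, it follows that $\Ad(b_\tau^n)\log u_\tau\in\fh$ for large $n$. The space $\fh$ is $\Ad(A)$-invariant. So it contains $\log u_\tau$ together with all its root space components.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quadratic}{\rm(iii)}]
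Fix an open Weyl chamber $\tau_0$. For $c\in\bigcap_\tau\Omega_\tau$ let $u_{\pm\tau_0}(c)$ be the first factors in the decompositions \eqref{eq:factor} of $c$ for the faces $\pm\tau_0$. Define root vectors $X_\alpha(c)$ by
\[
\log u_{\tau_0}(c)+\log u_{-\tau_0}(c)=\sum_\alpha X_\alpha(c).
\]
With $\kappa$ denoting the Killing form, put
\[
\Omega=\Big\{c\in\bigcap_{\tau\in\cF}\Omega_\tau:\ \kappa\big(X_\alpha(c),X_{-\alpha}(c)\big)\ne0\ \text{ for all roots }\alpha\Big\}.
\]
This is a Zariski open subset of $\bG$. To see that it is non-empty, choose $\eta_\alpha\in\fg_\alpha$ with $\kappa(\eta_\alpha,\eta_{-\alpha})\ne0$ for all $\alpha$, and let $c=\exp(t\sum\eta_\alpha)$. For small $t$ this element lies in every $\Omega_\tau$, and $X_\alpha(c)=t\eta_\alpha+O(t^2)$. So $c\in\Omega$ for small $t\ne0$.

Consequently $\{(g,g')\in G\times G:g\,g'^{-1}\in\Omega\}$ is open and dense in $G\times G$. By \eqref{eq:approx}, the elements $g\in\bG(K)\cap G$ with $c(g)\in\Omega$ are dense in $G$. Take such a $g$, put $X_\alpha=X_\alpha(c(g))$, and let $H$ be as in (ii). By (ii), $\fh$ contains all the non-zero vectors $X_\alpha$. This is the first assertion.

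Now let $\fn$ be an ideal of $\fh$ with $\fa_0=\fn\cap\fa\ne0$, and let $\alpha$ be a root which does not vanish on $\fa_0$. Bracketing with $\fa_0$ shows that $X_{\pm\alpha}\in\fn$. Let $\mathfrak s\subset\fn$ be the subalgebra generated by these two vectors. They are nilpotent, so $\mathfrak s$ is the Lie algebra of a real algebraic subgroup of $\Aut(\fg)$ \cite[\S7]{B2}. Such an algebra contains the hyperbolic part, in the real Jordan decomposition, of each of its elements \cite[\S4.3]{WM}.

The centralizer of $\fa$ in $\fg$ is an orthogonal sum $\fa\oplus\mathfrak m$, where $\mathfrak m$ consists of elliptic elements. If $t_\alpha\in\fa$ is the Killing dual of $\alpha$, then
\[
[X_\alpha,X_{-\alpha}]\in\kappa(X_\alpha,X_{-\alpha})\,t_\alpha+\mathfrak m .
\]
The hyperbolic part of this bracket is a non-zero multiple of $t_\alpha$. Hence $t_\alpha\in\fa_0$.

We have shown that each root $\alpha$ either vanishes on $\fa_0$ or has $t_\alpha\in\fa_0$. So $\fa_0$ is invariant under the Weyl group. As $\fg$ is simple, the Weyl group acts irreducibly on $\fa$, and $\fa_0=\fa$.
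\end{proof}

\section{Proof of Theorem \ref{thm:Sp}}\label{sec:Sp}

We begin by putting the lattice in a standard form. By the arithmeticity theorem and the classification of forms of type $C_m$ \cite[\S2.3]{PR}, we may identify $G$ with $\bG(\R)$ so that $\Gamma$ is commensurable with $\bG(\cO_F)$. Here $F\subset\R$ is totally real, $B$ is a quaternion algebra over $F$ which splits at the given place and ramifies at the other real places, and $\bG$ is the unitary group of a Hermitian form $\sum_{i=1}^m a_i\bar z_iz_i$ over $B$ which is definite at those other places. After scaling, the $a_i\in F$ are positive at the ramified real places. They are then reduced norms, by the Hasse--Schilling--Maass theorem. So we may assume that
\[
\bG=\{g\in\GL_m(B):\bar g^\T g=I\}.
\]

Identify $B\otimes_F\R$ with the algebra of real $2\times2$ matrices. Then $G$ acts on $(\R^2)^m=\R^m\oplus\R^m$ as the standard symplectic group. We use the following notation.
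\begin{itemize}
\item $L\cong\SL_2(\R)^m$ is the group of diagonal matrices in $\bG(\R)$.
\item $H_0\cong\SL_2(\R)$ is the group of scalar matrices $\diag(h,\dots,h)$. The group $\Gamma_0=\Gamma\cap H_0$ is a lattice in $H_0$.
\item For $M\in\GL_m(\R)$, we let $\hat M\in G$ act on $\R^m\oplus\R^m$ by $\big(M,(M^\T)^{-1}\big)$.
\item $A\subset L$ is the group of all $\hat D$ with $D$ positive diagonal, and $d_t=\widehat{e^tI}\in A\cap H_0$.
\end{itemize}
Note that $d_t$ commutes with every $\hat M$. For orthogonal $k$, the element $\hat k$ is the matrix $k$ itself, viewed as having scalar entries, and so it commutes with $H_0$.

\begin{prop}\label{prop:Sp}
Let $M\in\GL_m(\Q)$ be such that $MM^\T$ has no zero entries. Let $h\in H_0$ be such that the closure $Y$ of $\{d_th\Gamma_0:t\in\R\}$ in $H_0/\Gamma_0$ is compact and satisfies $\dim Y>2$. Then $x=\hat Mh\Gamma$ belongs to $\mathcal W$.
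\end{prop}

\begin{proof}
We first locate $\overline{Ax}$. For an ordering $w$ of $\{1,\dots,m\}$, let $A_w\subset A$ be the closed cone of those $\hat D$ for which the entries of $D$ are non-decreasing in the order $w$. These cones cover $A$. Let $N_w\subset\GL_m(\R)$ be the group of unipotent matrices which are upper triangular in the order $w$.

The Gram--Schmidt process gives $M=uDk$, where $u\in N_w$ is rational, $D$ is positive diagonal and $k$ is orthogonal. For $a\in A_w$ we have
\begin{equation}\label{eq:Sp}
ax=(a\hat ua^{-1})\,(a\hat Dh)\,\hat k\Gamma .
\end{equation}
The first factor stays in a compact subset $C_w$ of $\hat N_w$. The second is an element of $L$ of the form $(d_{t_1}h,\dots,d_{t_m}h)$.

The rows of $k$ are proportional to those of the rational matrix $u^{-1}M$. So the orthogonal projections $P_1,\dots,P_m$ onto them are rational, and
\[
(b_1,\dots,b_m)\mapsto\hat k^{-1}\diag(b_1,\dots,b_m)\hat k=\sum_ib_iP_i
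\]
is defined over $F$. Hence there is a finite index subgroup $\Delta\subset\Gamma_0$ such that $\ell\mapsto\ell\hat k\Gamma$ factors through a smooth map $\psi_w:(H_0/\Delta)^m\to X$. Let $Y'$ be the preimage of $Y$ in $H_0/\Delta$. By \eqref{eq:Sp},
\[
A_wx\subset C_w\,\psi_w(Y'\times\dots\times Y').
\]
The set on the right is compact, and its dimension is at most
\[
\tfrac12m(m-1)+3m<m(2m+1)=\dim X.
\]
Taking the union over $w$, we see that $\overline{Ax}$ is compact and nowhere dense.

The rest of the proof follows \cite[\S2]{WW}. Let $\tilde Y\subset H_0$ be the preimage of $Y$. Since $d_tx=\hat Md_th\Gamma$, the set $\overline{Ax}$ contains $A\hat M\tilde Y\Gamma$. Suppose that $Ax$ is not countably strongly inhomogeneous. As $A$ is itself a proper closed subgroup, $A\hat M\tilde Y$ is then covered by countably many cosets $H_jf_j$, $j\geq 1$, of proper closed subgroups of $G$.

For each $y\in\tilde Y$, Baire's theorem gives a coset which contains an open subset of $A\hat My$. For this coset $A\subset H_j$ and $\hat My\in H_jf_j$. Since $\dim\tilde Y>2$, some index $j$ serves for a set $Y_j\subset\tilde Y$ with $\dim Y_j>2$. The closed subgroup $H_0\cap\hat M^{-1}H_j\hat M$ contains $Y_jY_j^{-1}$, so it has dimension $3$ and equals $H_0$. Thus $\Lie(H_j)$ contains $\fa$ and the two matrices
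\[
\begin{pmatrix}0&MM^\T\\0&0\end{pmatrix},\qquad\begin{pmatrix}0&0\\(MM^\T)^{-1}&0\end{pmatrix}.
\]
It therefore contains their root space components. Write the roots as $\pm\epsilon_p\pm\epsilon_q$ and $\pm2\epsilon_p$. The first matrix gives the root spaces of all $\epsilon_p+\epsilon_q$ and all $2\epsilon_p$. The second has positive diagonal entries in its lower block, and gives those of all $-2\epsilon_p$. These root spaces generate $\fg$. So $H_j=G$, a contradiction.
\end{proof}

It remains to find many elements $h$ as in the proposition. A subset of a manifold is called {\sl thick} if it has full Hausdorff dimension in every non-empty open set.

\begin{lem}\label{lem:thick}
The set of $h\in H_0$ satisfying the hypothesis of Proposition \ref{prop:Sp} is thick in $H_0$.
\end{lem}

\begin{proof}
If $\Gamma_0$ is cocompact, then by ergodicity $Y=H_0/\Gamma_0$ for almost every $h$.

Suppose that $\Gamma_0$ is non-uniform. Einsiedler, Kleinbock and Rao \cite[Corollary 1.5]{EKR} proved that, for every $\varepsilon>0$, there is a thick set of points of $H_0/\Gamma_0$ whose forward $d_t$-orbit has compact closure of dimension greater than $3-\varepsilon$. We use this with $\varepsilon=1$.

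The two endpoints of the geodesic determined by $h$, together with a time parameter, give smooth local coordinates on $H_0$. The property above depends only on the forward endpoint. Indeed, forward asymptotic orbits have the same limit set, and a single orbit has dimension one. So the forward endpoints with this property form a thick subset $E^+$ of the circle. Applying the same result to the reversed flow, we get a thick set $E^-$ of backward endpoints for which the backward orbit is bounded. Every $h$ with endpoints in $E^+\times E^-$ satisfies the hypothesis. These $h$ form a thick set, since the dimension of a product is at least the sum of the dimensions of the factors \cite[Ch.\ 7]{F}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Sp}]
Fix an invertible matrix $M$ with positive rational entries, and a non-empty open set $O\subset X$. By real approximation there is $q\in\bG(F)$ with $\hat Mq\Gamma\in O$. The lattice $q\Gamma q^{-1}$ is again commensurable with $\bG(\cO_F)$, and $G/q\Gamma q^{-1}$ is equivariantly isomorphic to $X$. Applying Proposition \ref{prop:Sp} and Lemma \ref{lem:thick} to it, we get a thick set $\mathcal H\subset H_0$ such that $\hat Mhq\Gamma\in\mathcal W$ for all $h\in\mathcal H$.

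The set $\mathcal W$ is $A$-invariant. Let $A'=\{\hat D\in A:\det D=1\}$. The intersection of $\fa$ with $\Ad(\hat M)\Lie(H_0)$ is the Lie algebra of $\{d_t\}$, which meets $\Lie(A')$ trivially. So the map
\[
A'\times H_0\to X,\qquad(a,h)\mapsto a\hat Mhq\Gamma,
\]
embeds a neighborhood of $(e,e)$ into $O$. It sends $A'\times\mathcal H$ into $\mathcal W$. Therefore $\dim(\mathcal W\cap O)\ge(m-1)+3=m+2$.
\end{proof}

\begin{thebibliography}{Mau}
\small

\bibitem[B1]{B1} A.\ Borel, \textit{Compact Clifford--Klein forms of symmetric spaces}, Topology {\bf 2} (1963), 111--122.

\bibitem[B2]{B2} \bysame, \textit{Linear algebraic groups}, 2nd ed., Graduate Texts in Math.\ {\bf 126}, Springer, New York, 1991.

\bibitem[Bv]{Bv} M.\ Borovoi, \textit{Abelianization of the second nonabelian Galois cohomology}, Duke Math.\ J.\ {\bf 72} (1993), 217--239.

\bibitem[EKL]{EKL} M.\ Einsiedler, A.\ Katok and E.\ Lindenstrauss, \textit{Invariant measures and the set of exceptions to Littlewood's conjecture}, Ann.\ of Math.\ (2) {\bf 164} (2006), 513--560.

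\bibitem[EKR]{EKR} M.\ Einsiedler, D.\ Kleinbock and A.\ Rao, \textit{Constructing bounded orbits of special types on homogeneous spaces}, arXiv preprint (2025).

\bibitem[F]{F} K.\,J.\ Falconer, \textit{Fractal geometry: mathematical foundations and applications}, Wiley, Chichester, 1990.

\bibitem[H]{H} G.\ Harder, \textit{Bericht \"uber neuere Resultate der Galoiskohomologie halbeinfacher Gruppen}, Jber.\ Deutsch.\ Math.-Verein.\ {\bf 70} (1968), 182--216.

\bibitem[KM]{KM} D.\ Kleinbock and G.\,A.\ Margulis, \textit{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer.\ Math.\ Soc.\ Transl.\ Ser.\ 2 {\bf 171} (1996), 141--172.

\bibitem[L]{L} E.\ Lindenstrauss, \textit{Recent progress on rigidity properties of higher rank diagonalizable actions and applications}, in: Dynamics, geometry, number theory: the impact of Margulis on modern mathematics, Univ.\ Chicago Press, Chicago, 2022, 362--425.

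\bibitem[LS]{LS} E.\ Lindenstrauss and U.\ Shapira, \textit{Homogeneous orbit closures and applications}, Ergodic Theory Dynam.\ Systems {\bf 32} (2012), 785--807.

\bibitem[LW]{LW} E.\ Lindenstrauss and B.\ Weiss, \textit{On sets invariant under the action of the diagonal group}, Ergodic Theory Dynam.\ Systems {\bf 21} (2001), 1481--1500.

\bibitem[M1]{M1} G.\,A.\ Margulis, \textit{Discrete subgroups of semisimple Lie groups}, Springer, Berlin, 1991.

\bibitem[M2]{M2} \bysame, \textit{Problems and conjectures in rigidity theory}, in: Mathematics: frontiers and perspectives, Amer.\ Math.\ Soc., Providence, RI, 2000, 161--174.

\bibitem[Mau]{Mau} F.\ Maucourant, \textit{A nonhomogeneous orbit closure of a diagonal subgroup}, Ann.\ of Math.\ (2) {\bf 171} (2010), 557--570.

\bibitem[PR]{PR} V.\ Platonov and A.\ Rapinchuk, \textit{Algebraic groups and number theory}, Academic Press, Boston, MA, 1994.

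\bibitem[R]{R} M.\ Ratner, \textit{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math.\ J.\ {\bf 63} (1991), 235--280.

\bibitem[S]{S} U.\ Shapira, \textit{A solution to a problem of Cassels and Diophantine properties of cubic numbers}, Ann.\ of Math.\ (2) {\bf 173} (2011), 543--557.

\bibitem[T1]{T1} G.\ Tomanov, \textit{Margulis' conjecture for the locally divergent orbits on real Hilbert modular space forms}, Oberwolfach Rep.\ {\bf 7} (2010), 1747--1749.

\bibitem[T2]{T2} \bysame, \textit{Locally divergent orbits on Hilbert modular spaces}, Int.\ Math.\ Res.\ Not.\ (2013), 1404--1433.

\bibitem[T3]{T3} \bysame, \textit{Closures of locally divergent orbits of maximal tori and values of homogeneous forms}, Ergodic Theory Dynam.\ Systems {\bf 41} (2021), 3142--3177.

\bibitem[WW]{WW} Z.\,W.\ Wang and Y.\ Wei, \textit{Inhomogeneous bounded orbits of diagonal groups}, preprint (2026), {\tt arXiv:2612.46066}.

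\bibitem[WM]{WM} D.\ Witte Morris, \textit{Ratner's theorems on unipotent flows}, Univ.\ Chicago Press, Chicago, 2005.

\end{thebibliography}
\end{document}
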